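\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Pip}{\widehat{\Pi}_\infty}
\DeclareMathOperator{\Spec}{Spec}
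\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Gal}{Gal}
\newcommand{\gp}{\mathrm{gp}}

\begin{document}

\title[Wild Kato-Nakayama spaces]{Wild Kato-Nakayama spaces and the profinite homotopy type of $p$-adic log schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a log smooth scheme over the ring of integers of a $p$-adic field, the homotopy type of the log special fiber accounts for the generic fiber only away from $p$. We attach a space to each thickening of the log special fiber, and prove that these spaces compute the whole profinite homotopy type of the generic fiber. The thickening that is needed depends only on the coefficients. Thus the maps from the geometric generic fiber to a $\pi$-finite space $V$ are a functor of the reduction modulo an explicit power of $p$, which is independent of the scheme, its dimension and the ground field. For covers with finite group $G$, every exponent larger than $v_p(\#G)+1/(p-1)$ works, and this is optimal. We prove a version for arbitrary models of smooth varieties, and deduce a non-abelian form of Fontaine's ramification bound.
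\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

One of the purposes of log geometry is to read off the topology of a degenerating family from its special fiber. Over $\mathbb{C}$ this is achieved by the Kato-Nakayama space \cite{KN}. Carchedi, Scherotzke, Sibilla and Talpo \cite{CSST1} proved that this space has the same profinite completion as the infinite root stack of \cite{TV}. They used the latter to define a profinite homotopy type for log schemes over any base, and compared it in \cite{CSST2} with the Kummer \'etale topos.

For a family over a $p$-adic ring, this homotopy type misses a large part of the topology. The log special fiber does control the generic fiber away from $p$ (see \cite{Na,Ki1}, and \cite{AHLS} for recent work on tame fundamental groups). On the other hand an elliptic curve with supersingular reduction has many \'etale covers of degree $p$, and its special fiber has none. It is then natural to ask how much of the family is needed in order to see the rest of the profinite homotopy type.

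In this paper we answer this question. Each finite piece of the homotopy type is a functor of a finite thickening of the log special fiber, and the order of the thickening can be written down in advance.

\subsection{Profinite homotopy types and $p$-adic precision}

Let $K$ be a complete discretely valued field of characteristic $0$ with perfect residue field of characteristic $p$. Let $\pi$ be a uniformizer, $e$ the absolute ramification index, and $C$ the completion of $\overline K$. For a log scheme $X$ locally of finite type over $\cO_K$, we denote by $X_\eta$ the part of the rigid analytic generic fiber on which the log structure is trivial.

The profinite homotopy type of $X_{\eta,C}$ is described by its maps to $\pi$-finite spaces $V$. We write $[X_{\eta,C},V]$ for the set of homotopy classes of such maps. For $V=BG$ this is the set of $G$-covers, and for an Eilenberg-MacLane space it is a cohomology group.

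If $G$ is a finite group of order prime to $p$, put $c(G)=0$. Otherwise put
$$c(G)=v_p(\#G)+\frac1{p-1},$$
where the order $\#G$ is replaced by the exponent when $G$ is abelian. For a connected $\pi$-finite space $V$ we set
$$\mu(V)=\sum_{j\ge1}j\,c(\pi_jV),\qquad \nu(V)=\sum_{j\ge1}(2j-1)\,c(\pi_jV).$$

\subsection{The comparison map and the equivalence}

For each rational number $r>0$ we construct a v-sheaf $X_{[r]}$, the \emph{wild Kato-Nakayama space} of level $r$. It depends only on the log scheme $X\otimes\cO_K/\pi^n$, for any $n\ge er$, and it receives a canonical map $\Phi_r\colon X_\eta\to X_{[r]}$. Our main result is the following.

\begin{theorem*}[see Theorem \ref{thm:main} and Corollary \ref{cor:functor}]
Let $X$ be log smooth over $\cO_K$.
\begin{enumerate}
\item The maps $\Phi_r$ induce an equivalence of profinite spaces
$$\Pip(X_{\eta,C})\xrightarrow{\ \sim\ }\varprojlim_r\Pip(X_{[r],C}).$$
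\item Let $V$ be a connected $\pi$-finite space, and let $n>e\,\nu(V)$. Then the functor $X\mapsto[X_{\eta,C},V]$, with its Galois action, factors through $X\mapsto X\otimes\cO_K/\pi^n$.
\end{enumerate}
\end{theorem*}

We do not assume that $X$ is proper or quasi-compact. Two schemes with the same reduction need not lie in a common family, and a morphism between reductions need not lift. For example, let $p$ be odd, and take two smooth proper $\bZ_p$-schemes that are isomorphic modulo $p^2$. Then their geometric generic fibers have the same $G$-covers, for every group $G$ whose order is not divisible by $p^2$.

The bound is optimal for $V=B(\bZ/p^m)$ (Example \ref{ex:sharp}). We make no such claim for the contribution of the higher homotopy groups. Theorem \ref{thm:singular} extends part (2), with a larger bound, to arbitrary models of smooth varieties.

The closest earlier result that we know is due to Hahn, Levy and Senger \cite{HLS}. Using syntomic cohomology, they show that the mod $p^m$ \'etale cohomology of the generic fiber of a smooth formal scheme depends only on a finite thickening of the special fiber. This is the abelian case of (2), with different bounds. In the non-abelian direction, Kisin \cite{Ki2} proved local constancy theorems inside a given $p$-adic family, on neighborhoods that depend on the family.

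Our proof uses no $p$-adic Hodge theory. The fibers of $\Phi_r$ are $p$-adic polydiscs. These are far from contractible, but Dwork and Robba \cite{DR} found that a cover of a disc splits over a smaller disc whose radius depends only on the degree (see also \cite{Lu}). We show that one such shrinking serves in all dimensions and in all cohomological degrees, and globalize by obstruction theory. The idea of letting perfectoid rings modulo a pseudo-uniformizer map to a scheme comes from the work of Heuer \cite{He} and Gleason \cite{Gl}.

\subsection{The action of the Galois group}

The space $X_{[r]}$ also depends on $K$ only through a truncation. This leads to a bound on ramification. We denote by $G_K^u$ the upper ramification groups, numbered as in \cite{Se}.

\begin{theorem*}[see Theorem \ref{thm:galois}]
Let $X$ be proper and log smooth over $\cO_K$, and let $U\subseteq X_K$ be the trivial locus of the log structure. Let $V$ be a connected $\pi$-finite space. Assume that $U=X_K$, or that $V=BG$. Then $G_K^u$ acts trivially on $[U_{\overline K},V]$ for all $u>e\,\mu(V)$.
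\end{theorem*}

Bounds of this kind for abelian coefficients go back to Fontaine \cite{Fo}; see also \cite{CL}, whose bounds grow more slowly with the cohomological degree than ours. The theorem applies to Belyi covers with an arbitrary group $G$: the ramification breaks at $p$ of the field of moduli are at most $v_p(\#G)+1/(p-1)$. Stronger statements are known under assumptions on the Sylow $p$-subgroup of $G$ \cite{Bec,We,Ob}.

The proof builds on Deligne's theory of truncated valuation rings \cite{De}, on its geometric form due to Abbes and Saito \cite{AS}, and on Hattori's use of tilting in ramification theory \cite{Hat}. For related bounds on $\ell$-adic nearby cycles see \cite{Le,HT,Hu}.

\subsection*{Description of content}

Section \ref{sec:prof} sets up profinite homotopy types of v-sheaves. In Section \ref{sec:map} we construct $\Phi_r$ and determine its fibers, whose topology is studied in Section \ref{sec:discs}. The main theorem is proved in Section \ref{sec:equiv}, and the ramification bound in Section \ref{sec:galois}. Section \ref{sec:def} contains some closing remarks. The appendix states the results from the literature on which we rely.

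\subsection*{Notations and conventions}

The scheme $\Spec\cO_K$ carries the log structure $\cO_K\setminus\{0\}$. Log smooth schemes are fine, saturated and locally of finite type. A scheme over $\cO_K$ is given the log structure pulled back from the base.

We follow \cite{Sch} for perfectoid spaces and v-sheaves, including the set-theoretic conventions, and identify a rigid space with its diamond. A \emph{test space} is a strictly totally disconnected perfectoid space. Test spaces form a basis of the v-topology. A subscript $T$ denotes base change to a v-sheaf $T$ over $\Spd K$. A \emph{local system} is a locally constant sheaf with finite stalks. For $a\in\bQ$, we denote by $\bD(a)$ the closed disc $|t|\le|p|^a$ over $K$.

\section{Profinite homotopy types}\label{sec:prof}

In this section we fix the homotopical language. As in \cite{CSST1}, a space is $\pi$-finite if it has finitely many components and finitely many non-zero homotopy groups, all of them finite. A profinite space is a pro-object in $\pi$-finite spaces.

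\begin{definition}
Let $\cY$ be a v-sheaf and $V$ a $\pi$-finite space. We denote by $\Map(\cY,V)$ the space of sections over $\cY$ of the constant sheaf with value $V$, and by $[\cY,V]$ its set of components. The \textbf{profinite homotopy type} $\Pip(\cY)$ is the profinite space that corepresents the left exact functor $V\mapsto\Map(\cY,V)$.
\end{definition}

We use the same notation for schemes, with the \'etale topology.

Let $\Phi\colon\cU\to\cY$ be a map of v-sheaves and $F$ an abelian sheaf on $\cY$. We write $H^j(\cY,\cU;F)$ for the cohomology of the fiber of $R\Gamma(\cY,F)\to R\Gamma(\cU,F)$. Let $V_j$ be the Postnikov truncations of $V$. For $j\ge2$, the map $V_j\to V_{j-1}$ is a $j$-gerbe banded by a local system $\pi_j$ on $V_1$. The classification of gerbes \cite[Section 7.2.2]{HTT} gives the usual obstruction theory.

\begin{lemma}\label{lem:obs}
Let $j\ge2$, and let $g\colon\cY\to V_{j-1}$ be a map.
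\begin{enumerate}
\item A lift of $g$ to $V_j$ over $\cU$ extends to $\cY$ if and only if a class in $H^{j+1}(\cY,\cU;\pi_j)$ vanishes.
\item Given two lifts over $\cY$, a homotopy between them over $\cU$ extends to $\cY$ if and only if a class in $H^{j}(\cY,\cU;\pi_j)$ vanishes.
\end{enumerate}
Both classes are natural in $\cU\to\cY$.
\end{lemma}

The same classification shows that the homotopy groups of a space of lifts are cohomology groups with coefficients in $\pi_j$. Hence a map of v-sheaves induces an equivalence on $\Pip$ as soon as it does so on local systems of bounded rank and on their cohomology. The same holds for a map from a v-sheaf to a cofiltered system. Together with \ref{app:diamonds} and \ref{app:affinoids}, this gives the following.

\begin{lemma}\label{lem:cont}
Let $Y$ be a quasi-compact separated rigid space over $C$, and $S$ a test space over $C$. Let $\Spa(C',C'^+)$ be a connected component of $S$. Then
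$$\varinjlim_{S'}\Map(Y\times_CS',V)\simeq\Map(Y_{C'},V),$$
where $S'$ runs through the open and closed neighborhoods of this component.
\end{lemma}

\begin{proof}
By \ref{app:diamonds}, the left-hand side is $\Map(Y\times_C\Spa(C',C'^+),V)$. If $Y$ is affinoid, this does not depend on $C'^+$ by \ref{app:affinoids}. The general case follows by descent along a finite affinoid cover.
\end{proof}

\begin{definition}
A map of v-sheaves $\Phi\colon\cU\to\cY$ is \textbf{connected} if it is surjective, and $E\to\Phi_*E$ is an isomorphism for every finite set $E$.
\end{definition}

\begin{remark}\label{rmk:conn}
Direct images for the v-topology commute with every base change. So connectedness is stable under base change and is local on $\cY$. If $\Phi$ is connected, then $\Phi^*$ is fully faithful on local systems. It follows that a local system or torsor on $\cU$ that descends locally on $\cY$ descends to $\cY$. Finally, if $\Psi$ is surjective and $\Phi\circ\Psi$ is connected, then $\Phi$ is connected.
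\end{remark}

\section{Construction of the map}\label{sec:map}

A point of the Kato-Nakayama space is a map from a fixed log point. In this section we replace this log point by a family of thick ones.

Let $S=\Spa(R,R^+)$ be a test space over $K$, and let $r>0$ be rational. Since \'etale covers of $S$ split, $R^+$ contains elements $p^r$. Put $N=R^+\cap R^\times$. We denote by $S_r$ the scheme $\Spec R^+/p^r$, with the log structure associated with $N\to R^+/p^r$.

The connected components of $S_r$ are the spectra of the strictly henselian local rings $C'^+/p^r$, where $\Spa(C',C'^+)$ runs through the components of $S$. Hence every \'etale cover of $S_r$ has a section. We also have
$$\Gamma(S_r,M)=N/(1+p^rR^+).$$
Indeed, both sides define sheaves on $\pi_0(S)$ with stalks $(C'^+\setminus\{0\})/(1+p^rC'^+)$.

\begin{definition}
Let $X$ be a fine saturated log scheme over $\cO_K$. Its \textbf{wild Kato-Nakayama space} of level $r$ is the v-sheaf $X_{[r]}$ over $\Spd K$ associated with the presheaf
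$$S\longmapsto\Hom_{\cO_K}(S_r,X).$$
\end{definition}

If $n\ge er$, then $\pi^n$ vanishes on $S_r$. So $X_{[r]}$ is a functor of the log scheme $X\otimes\cO_K/\pi^n$. There are evident maps $X_{[r']}\to X_{[r]}$ for $r'\ge r$.

Suppose that $X$ is locally of finite type. A map $S\to X_\eta$ is a map $\operatorname{Spf}R^+\to X$ that takes the local sections of $M_X$ into $N$. Reduction modulo $p^r$ defines compatible maps
$$\Phi_r\colon X_\eta\longrightarrow X_{[r]}.$$

\begin{example}
Let $X=\bA^1$, with the log structure given by the origin and the special fiber. Then $X_\eta$ is the punctured unit disc. The space $X_{[r]}$ is its quotient by the multiplicative group $1+\bD(r)$.
\end{example}

The general log smooth case looks the same.

\begin{proposition}\label{prop:fibers}
Let $X$ be log smooth over $\cO_K$. Then $\Phi_r$ is surjective. Moreover $X_\eta$ has a cover by maps $T\to X_\eta$ for which there are isomorphisms
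$$X_\eta\times_{X_{[r]}}T\cong\bD(r)^d\times T$$
over $T$, for all $r$, compatible with the inclusions as $r$ varies.
\end{proposition}

\begin{proof}
\textbf{Step 1} (the local case). Suppose that $X=\Spec A$ has a chart $\bN\to Q$ as in \ref{app:charts}. A point of $X_\eta(S)$ is an $\cO_K$-homomorphism $A\to R^+$ that sends $Q$ into $N$. A map $f\colon S_r\to X$ consists of an $\cO_K$-homomorphism $A\to R^+/p^r$ and a compatible homomorphism $Q\to N/(1+p^rR^+)$ sending $1\in\bN$ to $\pi$.

The group $H=1+p^rR^+$ is uniquely divisible by the integers prime to $p$. Hence
$$\Ext^1(Q^\gp/\bZ,H)=0,\qquad \Hom(Q^\gp/\bZ,H)\cong H^d,$$
where $d$ is the rank of $Q^\gp/\bZ$. Therefore $Q^\gp\to R^\times/H$ lifts to a homomorphism $Q^\gp\to R^\times$ sending $1$ to $\pi$, and the lifts form a torsor under $H^d$.

Each lift takes $Q$ into $N$, so it defines a map $\cO_K\otimes_{\bZ[\bN]}\bZ[Q]\to R^+$. Since $A$ is \'etale over this ring and $R^+$ is $p$-adically complete, this map has a unique extension to $A$ that lifts $f$. Thus the points of $X_\eta(S)$ above $f$ form a torsor under $H^d$. After sheafifying we obtain both assertions, with $T=X_\eta$.

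\textbf{Step 2} (the global case). Take a strict \'etale cover $X'\to X$ by a disjoint union of charts. Every map $S_r\to X$ lifts to $X'$, so $\Phi_r$ is surjective. By the infinitesimal lifting property we have $X'_\eta=X_\eta\times_{X_{[r]}}X'_{[r]}$. The cover $X'_\eta\to X_\eta$ then has the required property, by Step 1.
\end{proof}

\section{The topology of $p$-adic discs}\label{sec:discs}

In this section we show that the inclusion of a small polydisc into a large one behaves like a constant map. The first lemma is a form of the theorem of Dwork and Robba \cite{DR}. We give a proof, since we need the constant.

\begin{lemma}\label{lem:DR}
Let $C'$ be a complete algebraically closed extension of $K$, and let $b-a>c(G)$. Then every $G$-torsor on $\bD(a)_{C'}$ is trivial on $\bD(b)_{C'}$.
\end{lemma}

\begin{proof}
We may assume that $a=0$. A torsor under an abelian group is a product of torsors under cyclic groups. So we may assume that $c(G)$ is computed from the order of $G$.

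Let $B$ be the affinoid algebra of the torsor, $\|\cdot\|$ its supremum norm, and $\partial$ the extension of $d/dt$ to $B$. Put $\lambda=|p|^{c(G)}$. The formal section of the torsor through a $C'$-point $y$ is
$$\beta\longmapsto\sum_{n\ge0}\frac{\partial^n\beta}{n!}(y)\,(t-t(y))^n\qquad(\beta\in B).$$
We claim that
\begin{equation}\label{eq:cauchy}
\|\partial^n\beta/n!\|\,\lambda^n\le\|\beta\|.
\end{equation}
Granting this, the formal section through a point above $0$ converges for $|t|<\lambda$, which proves the lemma.

By \ref{app:reduction}, the norm of $\partial^n\beta$ is attained at a point $y$ whose residue class is an open unit disc. This disc is a connected component of the preimage of the residue disc of $t(y)$. It is therefore a finite \'etale cover of the latter, of degree $D$ dividing $\#G$. In a coordinate $z$ centered at $y$, the cover is given by
$$t-t(y)=f(z)=\sum_{i\ge1}a_iz^i,\qquad |a_i|\le1,\quad|a_D|=1.$$
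Since $f'$ has no zeros in the open unit disc, we have $|ia_i|\le|a_1|$ for all $i$. In particular $|a_1|\ge|D|$.

If $p\nmid\#G$, then $|a_1|=1$ and $f$ is an isomorphism. In general, the inequality $v_p(i)\le(i-1)/(p-1)$ gives
$$|a_iz^i|<|a_1z|\qquad\text{for }i\ge2\text{ and }0<|z|<|p|^{1/(p-1)}.$$
So $f$ maps the open disc of radius $|p|^{1/(p-1)}$ isomorphically onto the open disc of radius $|a_1|\,|p|^{1/(p-1)}$. In both cases, the section through $y$ exists on the open disc of radius $\lambda$. The function $\beta$ is bounded there by $\|\beta\|$, and Cauchy's inequality gives \eqref{eq:cauchy}.
\end{proof}

\begin{proposition}\label{prop:discs}
Let $T$ be a v-sheaf over $\Spd K$ and let $d\ge0$. Let $f_a\colon\bD(a)^d\times T\to T$ be the projection.
\begin{enumerate}
\item The map $f_a$ is connected.
\item If $b-a>c(G)$, then every $G$-torsor on $\bD(a)^d\times T$ becomes a pullback from $T$ on $\bD(b)^d\times T$.
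\item If $A$ is a finite abelian group and $b-a>c(A)$, then $R^if_{a*}A\to R^if_{b*}A$ is zero for every $i>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose first that $d=1$. Let $S\to T$ be a test space, which we may regard as a space over $C$. By Lemma \ref{lem:cont}, a locally constant function, torsor or cohomology class on a disc over $S$ is trivial locally on $S$ if it is trivial over each of the fields $C'$. Since $\bD(a)_{C'}$ is connected, we get (1). Lemma \ref{lem:DR} and Remark \ref{rmk:conn} then give (2), and also (3) for $i=1$. By \ref{app:affinoids}, we have $R^if_{a*}A=0$ for $i\ge2$.

The zero section now gives a splitting
$$Rf_{a*}A\cong A\oplus R^1f_{a*}A[-1].$$
Restriction to $\bD(b)$ respects these splittings, and it is zero on the second summand. Hence every class in $H^i(\bD(a)\times T,A)$ becomes a pullback from $T$ on $\bD(b)\times T$.

For general $d$, part (1) follows by composition. Apply the case $d=1$ to the first coordinate, with base $\bD(a)^{d-1}\times T$. After this coordinate has been shrunk, a given torsor or cohomology class is a pullback from $\bD(a)^{d-1}\times T$. We continue with the remaining coordinates, each of which is shrunk only once. In the end, the restriction to $\bD(b)^d\times T$ is a pullback from $T$. This proves (2). It also proves (3), because classes of positive degree vanish locally on $T$.
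\end{proof}

\section{The equivalence}\label{sec:equiv}

We now prove the main theorem. Throughout this section we fix a v-sheaf $T$ over $\Spd K$, for instance $\Spd C$ or $\Spd K$ itself.

\subsection{Log smooth schemes}

Let $X$ be log smooth over $\cO_K$. We abbreviate $\cU=X_{\eta,T}$ and $\cY_r=X_{[r],T}$.

\begin{proposition}\label{prop:relative}
The following statements hold.
\begin{enumerate}
\item Pullback along $\Phi_r\colon\cU\to\cY_r$ is fully faithful on local systems.
\item If $r>c(G)$, then every $G$-torsor on $\cU$ descends to $\cY_r$.
\item Let $F$ be a local system of abelian groups on $\cY_r$ with stalk $A$, and let $j\ge1$. If $r'-r>(j-1)\,c(A)$, then the map
$$H^j(\cY_r,\cU;F)\longrightarrow H^j(\cY_{r'},\cU;F)$$
is zero.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $T'\to\cU$ run through the base change of the cover in Proposition \ref{prop:fibers}. These v-sheaves also cover each $\cY_r$, and $\cU\times_{\cY_r}T'=\bD(r)^d\times T'$. By Proposition \ref{prop:discs}(1) the map $\Phi_r$ is connected, which gives (1).

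For (2), choose a rational number $r_0$ with $0<r_0<r-c(G)$. The pullback of the torsor to $\bD(r)^d\times T'$ extends to $\cU\times_{\cY_{r_0}}T'=\bD(r_0)^d\times T'$. By Proposition \ref{prop:discs}(2), it is a pullback from $T'$. So the torsor descends locally on $\cY_r$, and we conclude by Remark \ref{rmk:conn}.

For (3), let $\cK_r$ be the cone of $F\to R\Phi_{r*}F$. Then
$$H^j(\cY_r,\cU;F)=H^{j-1}(\cY_r,\cK_r).$$
Since $\Phi_r$ is connected, the cohomology sheaves of $\cK_r$ are the $R^i\Phi_{r*}F$ with $i\ge1$. This settles the case $j=1$.

Let $s>r+c(A)$, and let $q\colon\cY_s\to\cY_r$ be the transition map. Then $q^*\cK_r\to\cK_s$ is zero on cohomology sheaves. Indeed, we can check this on a cover of $T'$ on which $F$ is constant, and there it is Proposition \ref{prop:discs}(3).

The hypercohomology spectral sequence filters $H^{j-1}(\cY_r,\cK_r)$ by subquotients of the groups
$$H^{j-1-i}(\cY_r,R^i\Phi_{r*}F),\qquad 1\le i\le j-1.$$
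The passage from $r$ to $s$ preserves this filtration and is zero on its $j-1$ graded pieces. A composite of $j-1$ such maps is therefore zero.
\end{proof}

\begin{theorem}\label{thm:main}
Let $X$ be log smooth over $\cO_K$, and let $T$ be a v-sheaf over $\Spd K$.
\begin{enumerate}
\item The map $\Pip(X_{\eta,T})\to\varprojlim_r\Pip(X_{[r],T})$ is an equivalence.
\item Let $V$ be a connected $\pi$-finite space. Let $r>\mu(V)$ and $r'>r+\nu(V)-\mu(V)$. Then pullback along $\Phi_{r'}$ is a bijection
$$\operatorname{im}\bigl([X_{[r],T},V]\to[X_{[r'],T},V]\bigr)\xrightarrow{\ \sim\ }[X_{\eta,T},V].$$
\end{enumerate}
\end{theorem}

\begin{proof}
By parts (1) and (2) of Proposition \ref{prop:relative}, the category of local systems of bounded rank on $\cU$ is the colimit of the corresponding categories for the $\cY_r$. By parts (1) and (3), the cohomology of such a local system on $\cU$ is the colimit of its cohomology on the $\cY_r$. This proves (1).

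For (2), put $c_j=c(\pi_jV)$. The inductions below have finitely many steps, so we can distribute the slack in the strict inequalities among them.

\textbf{Step 1} (surjectivity). Let $\varphi\colon\cU\to V$ be a map. Its composite with $V\to V_1$ is a $\pi_1V$-torsor, which descends to $\cY_{r_1}$ for any $r_1>c_1$. Suppose that $\cU\to V_{j-1}$ has been extended to $\cY_{r_{j-1}}$. By Lemma \ref{lem:obs}, the obstruction to extending $\cU\to V_j$ compatibly lies in $H^{j+1}(\cY_{r_{j-1}},\cU;\pi_j)$. By Proposition \ref{prop:relative}(3), it vanishes on $\cY_{r_j}$ for any $r_j>r_{j-1}+jc_j$. Since $r>\sum_jjc_j$, the map $\varphi$ extends to $\cY_r$.

\textbf{Step 2} (injectivity). Consider two maps $\cY_r\to V$, and a homotopy between their pullbacks to $\cU$. After composing with $V\to V_1$, the homotopy extends to $\cY_r$ by Proposition \ref{prop:relative}(1). The obstruction to passing from $V_{j-1}$ to $V_j$ now lies in a relative $H^j$. It is killed by raising the level by any amount larger than $(j-1)c_j$. Since $r'-r>\sum_j(j-1)c_j$, the two maps become homotopic on $\cY_{r'}$.
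\end{proof}

\begin{corollary}\label{cor:functor}
Let $X$ and $X'$ be log smooth over $\cO_K$, and let $n>e\,\nu(V)$. Every morphism $X\otimes\cO_K/\pi^n\to X'\otimes\cO_K/\pi^n$ of log schemes over $\cO_K$ induces a $G_K$-equivariant map
$$[X'_{\eta,C},V]\longrightarrow[X_{\eta,C},V].$$
These maps are compatible with composition. They are natural in $V$, among the spaces that satisfy the bound. For the reduction of a morphism $X\to X'$ one obtains the usual pullback.
\end{corollary}

\begin{proof}
We can choose $r$ and $r'$ in Theorem \ref{thm:main} with $r'\le n/e$. The image that appears there is then a functor of the reduction modulo $\pi^n$. Equivariance holds because $X_{[r]}$ is defined over $K$.
\end{proof}

There is a similar statement for covers and for cohomology with twisted coefficients.

\begin{corollary}
Let $X$ and $X'$ be log smooth over $\cO_K$, and fix an isomorphism between their reductions modulo $\pi^n$.
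\begin{enumerate}
\item If $n>e\,c(G)$, then the groupoids of $G$-torsors on $X_{\eta,C}$ and $X'_{\eta,C}$ are canonically equivalent.
\item Let $F$ and $F'$ be the local systems obtained from corresponding $G$-torsors and a finite $G$-module $A$. If $i\ge1$ and $n>e\,\bigl(c(G)+(2i-1)c(A)\bigr)$, then there is a canonical isomorphism $H^i(X_{\eta,C},F)\cong H^i(X'_{\eta,C},F')$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) follows from Proposition \ref{prop:relative}(1) and (2). For (2), take $r>c(G)+i\,c(A)$ and $r'>r+(i-1)c(A)$ with $r'\le n/e$. By Proposition \ref{prop:relative}(3) and the long exact sequence of the pair, $H^i(\cU,F)$ is the image of $H^i(\cY_r,F)\to H^i(\cY_{r'},F)$.
\end{proof}

\begin{example}\label{ex:sharp}
The bound in Corollary \ref{cor:functor} is optimal for $V=B(\bZ/p^m)$, $m\ge1$. Let $1\le n\le e\,(m+\frac1{p-1})$, and let $X=\Spec\cO_K[x,(1+\pi^nx)^{-1}]$. Its generic fiber $X_\eta$ is the closed unit disc. The functions $1$ and $1+\pi^nx$ define two maps $X\to\bG_m$ that agree modulo $\pi^n$. The binomial series for $(1+\pi^nx)^{1/p^m}$ does not converge on the closed unit disc. So the two pullbacks of the Kummer torsor of degree $p^m$ are not isomorphic.
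\end{example}

\subsection{Arbitrary models}

It is not known whether smooth varieties always acquire log smooth models after a finite extension of $K$. We therefore give a version of the theorem that applies to every model.

Let $X$ be a scheme of finite type over $\cO_K$ whose generic fiber is smooth of pure dimension $d$. Let $\Spec\cO_K[x_1,\dots,x_m]/J$ be an affine open subscheme. Consider all products $g\Delta$, where $\Delta$ is a maximal minor of the Jacobian matrix of some $f_1,\dots,f_{m-d}\in J$, and $gJ\subseteq(f_1,\dots,f_{m-d})$. By the Jacobian criterion, the ideal generated by $J$ and these products contains a power $\pi^l$. We say that $X$ has \textbf{defect at most $h$} if it is covered by such opens with $l\le eh$. Every $X$ as above has defect at most $h$ for some rational $h\ge0$.

\begin{theorem}\label{thm:singular}
Let $V$ be a connected $\pi$-finite space with $\pi_jV=0$ for $j>s$, and put $c_j=c(\pi_jV)$. Suppose that
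$$n/e>c_1+6h+\sum_{j=2}^{s}(2j+1)(c_j+h).$$
Then, on schemes of defect at most $h$, the functor $X\mapsto[X_{\eta,T},V]$ factors through $X\mapsto X\otimes\cO_K/\pi^n$.
\end{theorem}

\begin{proof}
\textbf{Step 1} (Newton's method). Let $\Spa(R,R^+)$ be a test space, and let $r>h$. Let $x\in(R^+)^m$ satisfy $J(x)\subseteq p^{r+h}R^+$. Locally on the test space, one of the products $g(x)\Delta(x)$ divides $p^h$. We call \emph{free} the $d$ coordinates that do not occur in $\Delta$.

We look for a zero $y=x+p^rw$ of $f=(f_1,\dots,f_{m-d})$, where $w$ is integral and its free coordinates vanish. The inverse of the relevant Jacobian matrix has entries in $p^{-h}R^+$. So the equation takes the form
$$w=w_0+p^{r-h}P(w),$$
with $w_0$ and the polynomial map $P$ defined over $R^+$. It has a unique solution, by successive approximation. The element $g(y)\equiv g(x)$ still divides $p^h$, and hence $J(y)=0$.

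We draw two consequences, for $r>h$. Let $\cU=X_{\eta,T}$, and now let $\cY_r$ denote the image of $\cU$ in $X_{[r],T}$. First, $\cY_r$ is also the image of $X_{[r+h],T}$. It is thus a functor of the reduction modulo $\pi^n$ when $r+h\le n/e$.

Second, regard $\cR_r=\cU\times_{\cY_r}\cU$ as a v-sheaf over $\cU$ by the first projection. We can move the free coordinates of a point of $\cU$ by an element of $\bD(r+h)^d$, and then solve as above. Locally on $\cU$, this gives a map
$$\bD(r+h)^d\times\cU\longrightarrow\cR_r$$
that takes the zero section to the diagonal. By the uniqueness of the solution, it has the following property.
\begin{itemize}
\item[$(*)$] For every rational $c\ge0$, the inclusion $\cR_{r+h+c}\subseteq\cR_r$ factors through $\bD(r+h+c)^d\times\cU$.
\end{itemize}

\textbf{Step 2} (the analogue of Proposition \ref{prop:relative}). Polydiscs are connected. So by $(*)$, two sections of a local system over $\cR_r$ that agree on the diagonal agree on $\cR_{r+h}$. In particular, a section over $\cU$ of a local system on $\cY_r$ descends to $\cY_{r+h}$.

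Next consider a $G$-torsor on $\cU$. Let $r_0>h$ and $r_1>r_0+h+c(G)$. By $(*)$ and Proposition \ref{prop:discs}(2), locally on $\cU$ the two pullbacks of the torsor to $\cR_{r_1}$ are isomorphic, by a map that is the identity on the diagonal. Any two such maps agree on $\cR_{r_1+h}$, so they glue there. The cocycle condition holds on the diagonal. It therefore holds on $\cR_{r_1+2h}\times_\cU\cR_{r_1+2h}$, by $(*)$ applied to both factors. Thus every $G$-torsor descends to $\cY_r$ for $r>c(G)+4h$.

Finally, consider the cone $\cK_r$ attached to a local system with stalk $A$. It may now have cohomology in degree $0$ as well. By $(*)$ and Proposition \ref{prop:discs}(1) and (3), raising the level by more than $c(A)+h$ kills all its cohomology sheaves. So raising the level by more than $j\,(c(A)+h)$ kills the relative $H^j$.

\textbf{Step 3} (conclusion). We repeat the proof of Theorem \ref{thm:main}(2) with these estimates. It identifies $[\cU,V]$ with the image of $[\cY_r,V]\to[\cY_{r'},V]$ whenever
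$$r>c_1+4h+\sum_{j=2}^s(j+1)(c_j+h),\qquad r'>r+h+\sum_{j=2}^sj\,(c_j+h).$$
The hypothesis on $n$ allows us to choose these levels with $r'+h\le n/e$.
\end{proof}

\section{The action of the Galois group}\label{sec:galois}

In this section we let the map from $\cO_K$ to the test ring vary. This produces a connected family that joins a given map to $V$ with its conjugates under $G_K^u$. We may replace $K$ by the completion of its maximal unramified extension, so we assume that its residue field $k$ is algebraically closed. Put $W=W(k)$.

Let $S=\Spa(R,R^+)$ be a test space of characteristic $p$, and let $\bA=W(R^+)$. For an ideal $I\subseteq\bA$, let $S_I$ be $\Spec\bA/I$ with the log structure induced by the Teichm\"uller map $R^+\cap R^\times\to\bA$.

\begin{definition}
Let $X$ be a fine saturated log scheme over $\cO_K$. We denote by $X^\flat_{[r]}$ the v-sheaf associated with the presheaf that sends $S$ to the set of pairs $(I,f)$, where
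\begin{itemize}
\item $I=(\xi,[\varpi])$ for some $\xi$ primitive of degree one and some pseudo-uniformizer $\varpi$;
\item $f\colon S_I\to X$ is a map of log schemes;
\item up to a unit, the section $f^*(p)$ of the log structure is an element $a\in R^+\cap R^\times$ with $|a|^r=|\varpi|$.
\end{itemize}
For a finite extension $L/K$ we write $L_{[r]}$ for $(\Spec\cO_L)^\flat_{[r]}$.
\end{definition}

If $S^\sharp$ is an untilt of $S$ over $L$, then $S^\sharp_r=S_I$ for an ideal $I$ of this form. The log structures agree because the units of $R^\sharp$ have compatible $p$-power roots. We obtain maps $\Spd L\to L_{[r]}$, and the definitions give
\begin{equation}\label{eq:descent}
X_{[r]}=X^\flat_{[r]}\times_{K_{[r]}}\Spd K.
\end{equation}

\begin{lemma}\label{lem:witt}
The map $\Spd L\to L_{[r]}$ is connected.
\end{lemma}

\begin{proof}
Write $\cO_L=W[t]/(E)$ with $E$ an Eisenstein polynomial. Let $Z$ be the v-sheaf that parametrizes a map $k\to R^+$ together with an element $z\in[b]\cdot\bA^\times$, where $b$ is some pseudo-uniformizer.

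For such a $z$, the element $E(z)$ is a power of $z$ plus $p$ times a unit. So it is primitive of degree one, and $t\mapsto z$ makes $\bA/E(z)$ an untilt over $L$. This defines a map $Z\to\Spd L$. It is surjective, since for a given untilt we can take $z=[t^\flat]$. By Remark \ref{rmk:conn}, it suffices to show that $Z\to L_{[r]}$ is connected.

Let $(I,f)$ be an $S$-point of $L_{[r]}$, with $I=(\xi,[\varpi])$. The map $W\to\bA/I$ comes from a unique map $k\to R^+$, because $k$ is perfect. The lifts $z$ of the section $f^*(t)$ of the log structure form a coset $z_0(1+I)$.

We claim that each such $z$ maps to $(I,f)$. It suffices to show that $I=(E(z),[\varpi])$. Since $E(z)\in I$, we can write $E(z)=\alpha\xi+\beta[\varpi]$. In the $p$-torsion free ring $W(R^+/R^{\circ\circ})$ the element $[\varpi]$ vanishes, while $E(z)$ and $\xi$ are unit multiples of $p$. Hence $\alpha$ is a unit there, and so also in $\bA$. This proves the claim.

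Thus $(\gamma,\delta)\mapsto z_0(1+\gamma\xi+\delta[\varpi])$ is a surjection from $W(\cO^+)^2\times S$ onto $Z\times_{L_{[r]}}S$. Its source is the perfectoid unit ball over $S$ in countably many variables. The ring of this ball has the same idempotents as $R$, also after any base change, so the ball is connected over $S$. We conclude by Remark \ref{rmk:conn}.
\end{proof}

Let $L/K$ be a finite Galois extension, and put
$$\Omega_L=\Spd L\times_{K_{[r]}}\Spd C.$$
Each $K$-embedding $\iota\colon L\to C$ defines a section $x_\iota$ of $\Omega_L\to\Spd C$.

\begin{lemma}\label{lem:orbit}
Let $u=er$ and $\sigma\in G_K^u$. Every map from $\Omega_L$ to a finite set takes the same value at $x_\iota$ and at $x_{\sigma\iota}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:witt}, such a map factors through $\Theta=L_{[r]}\times_{K_{[r]}}\Spd C$. Identify $L$ with $\iota(L)$, and let $\alpha$ be a uniformizer of $L$. Its minimal polynomial over $K$ has the form $P(t)=t^m-\pi g(t)$, with $g(0)$ a unit.

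Let $\psi$ be the inverse of the Herbrand function $\varphi$ of $L/K$. Consider the closed disc over $C$
$$D=\{y\mid v_L(y-\alpha)\ge1+\psi(u)\}.$$
It contains $\alpha$ and $\sigma\alpha$, by the definition of the upper numbering. For $y\in D$, \cite[IV, \S3, Lemme 3]{Se} gives
$$v_K(P(y))\ge\frac1m\sum_{\tau\in\Gal(L/K)}\min\bigl(v_L(\tau\alpha-\alpha),\,1+\psi(u)\bigr)=1+\varphi(\psi(u))=1+u.$$

Now let $y$ be a point of $D$ with values in a test space $S=\Spa(R,R^+)$ over $C$. Then $P(y)\in\pi p^rR^+$. In particular $y$ is topologically nilpotent, $g(y)$ is a unit, and
$$y^m/g(y)\in\pi\,(1+p^rR^+).$$
So $\alpha\mapsto y$ defines a map of log schemes $S_r\to\Spec\cO_L$ over $\cO_K$. We obtain a map $D\to\Theta$ that sends $\alpha$ and $\sigma\alpha$ to the images of $x_\iota$ and $x_{\sigma\iota}$. Since $D$ is connected, the lemma follows.
\end{proof}

\begin{theorem}\label{thm:galois}
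Let $X$ be proper and log smooth over $\cO_K$, and let $U\subseteq X_K$ be the trivial locus. Let $V$ be a connected $\pi$-finite space. Assume that $U=X_K$, or that $V=BG$. Then $G_K^u$ acts trivially on $[U_{\overline K},V]$ for $u>e\,\mu(V)$.
\end{theorem}

\begin{proof}
We may assume that $u$ is rational, and we put $r=u/e$. Since $X$ is proper, $X_\eta$ is the analytification of $U$. By \ref{app:comparison}, the set $\Sigma=[U_{\overline K},V]$ is finite, and it equals $[X_{\eta,C'},V]$ for every complete algebraically closed extension $C'$ of $C$.

\textbf{Step 1} (a quasi-compact piece). There is a quasi-compact open $Y\subseteq X_{\eta,C}$ such that $\Sigma$ injects into $[Y_{C'},V]$ for all $C'$. If $U=X_K$, take $Y=X_{\eta,C}$.

If $V=BG$, consider the sheaf of isomorphisms between two non-isomorphic torsors. It is a finite \'etale cover of $X_{\eta,C}$ without a section. Its sections over each quasi-compact open form a finite set, so this set is empty for a large enough $Y$. It remains empty over $C'$, since $C$ is algebraically closed. Take a $Y$ that works for all pairs of torsors.

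\textbf{Step 2} (the family). An element of $\Sigma$ is represented by a map $\phi\colon U_L\to V$, for some finite Galois extension $L/K$. By Theorem \ref{thm:main}(2) with $T=\Spd L$, its analytification extends to a map
$$X_{[r]}\times_{\Spd K}\Spd L\longrightarrow V.$$
We pull this back along $\Omega_L\to\Spd L$. By \eqref{eq:descent}, its source becomes
$$X^\flat_{[r]}\times_{K_{[r]}}\Omega_L=X_{[r],C}\times_{\Spd C}\Omega_L.$$
Composing with $Y\to X_{[r],C}$, we obtain a map
$$\Psi\colon Y\times_{\Spd C}\Omega_L\longrightarrow V.$$
The two maps $\Omega_L\to\Spd K$ agree on the section $x_\iota$. So the restriction of $\Psi$ to $x_\iota$ is $\iota^*\phi|_Y$.

If $V=BG$, we can also define $\Psi$ on $X_{\eta,C}\times_{\Spd C}\Omega_L$ in the same way. In both cases, therefore, the restriction of $\Psi$ to any point $\Spd C'\to\Omega_L$ lies in the subset $\Sigma\subseteq[Y_{C'},V]$.

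\textbf{Step 3} (constancy). Let $S\to\Omega_L$ be a test space. On each connected component of $S$, the map $\Psi$ agrees with a unique element of $\Sigma$. By Lemma \ref{lem:cont}, it agrees with this element on an open and closed neighborhood. We obtain a locally constant function $S\to\Sigma$, functorial in $S$, and hence a map $\Omega_L\to\Sigma$. It sends $x_\iota$ to $\iota^*\phi$. Lemma \ref{lem:orbit} now shows that $G_K^u$ fixes $\iota^*\phi$.
\end{proof}

\begin{corollary}
Let $U$ be the complement of a finite set of $K$-rational points in $\bP^1_K$, or a smooth proper curve over $K$ with semistable reduction. Let $G$ be a finite group. Then the field of moduli over $K$ of every $G$-cover of $U_{\overline K}$ has upper ramification breaks at most $e\,c(G)$.
\end{corollary}

\begin{proof}
In both cases $U$ is the trivial locus of a proper log smooth curve over $\cO_K$. Moreover $\mu(BG)=c(G)$.
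\end{proof}

The bound does not depend on the genus, or on the number and position of the branch points. It is attained for $G=\bZ/p$ by the Tate curve over $\bQ_p$ with parameter $p$. In that case the fields of moduli generate $\bQ_p(\mu_p,p^{1/p})$, whose last break is $p/(p-1)$.

\section{The wild homotopy type of a log scheme}\label{sec:def}

The spaces of Section \ref{sec:map} make sense for log schemes that do not lift to $\cO_K$. Theorem \ref{thm:main} suggests the following terminology.

\begin{definition}
Let $X$ be a fine saturated log scheme over $\cO_K/\pi^n$. Its \textbf{wild profinite homotopy type} is the system of profinite spaces $\Pip(X_{[r],C})$, for $0<r\le n/e$, together with the action of $G_K$.
\end{definition}

For a log smooth $X$, this system determines $[X'_{\eta,C},V]$ for every log smooth lift $X'$ and every $V$ with $\nu(V)<n/e$. If the homotopy groups of $V$ have order prime to $p$, then $\nu(V)=0$ and the log special fiber suffices. This agrees with the tame theory \cite{Na,Ki1}, which is the range covered by the infinite root stack. A homotopy group of order divisible by $p$ requires a further thickening, and Example \ref{ex:sharp} shows that no single thickening serves for all $V$.

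The hypothesis that $K$ has characteristic $0$ is needed for the uniform bounds. In characteristic $p$, the covers $y^p-y=ax$ of the unit disc show that there is no constant as in Lemma \ref{lem:DR}.

\appendix
\section{}

We state here the results from the literature that are used in the text.

\subsection{Charts}\label{app:charts}
A log smooth scheme over $\cO_K$ is, \'etale locally, strict and \'etale over $\Spec(\cO_K\otimes_{\bZ[\bN]}\bZ[Q])$ near its special fiber. Here $1\in\bN$ maps to $\pi$, and $\bN\to Q$ is an injection of fine saturated monoids such that the torsion of $Q^\gp/\bZ$ has order prime to $p$ \cite[Theorem 3.5]{Ka}.

\subsection{Diamonds}\label{app:diamonds}
A test space has a profinite set of connected components. Each of them is of the form $\Spa(C',C'^+)$ with $C'$ algebraically closed, and is the limit of its open and closed neighborhoods \cite[Section 7]{Sch}.

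On a locally spatial diamond, local systems for the v-topology are finite \'etale covers, and their v-cohomology is their \'etale cohomology. For an analytic adic space, these agree with the usual notions. Finite \'etale covers and their cohomology turn cofiltered limits of spatial diamonds into colimits. See \cite[Sections 9, 11, 14 and 15]{Sch}.

The untilts of $\Spa(R,R^+)$ correspond to the ideals of $W(R^+)$ generated by an element that is primitive of degree one. If one such element divides another, they differ by a unit \cite[Section 3]{Sch}.

\subsection{Affinoids}\label{app:affinoids}
For an affinoid algebra $B$ over $C'$, the finite \'etale covers of $\Spa(B,B^+)$ and the cohomology of its local systems are those of $\Spec B$ \cite[Sections 1.6 and 3.2]{Hub}. In particular they do not depend on $B^+$.

If $C'$ is algebraically closed, then $H^i(\bD(a)_{C'},\bG_m)=0$ for $i\ge2$ \cite[Section 6.1]{Be1}. This also holds for $i=1$, as the Tate algebra in one variable is a principal ideal domain. In characteristic $0$, the Kummer sequence then gives $H^i(\bD(a)_{C'},A)=0$ for all $i\ge2$ and all finite abelian groups $A$.

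\subsection{Reduction}\label{app:reduction}
Let $B$ be a smooth affinoid algebra of pure dimension one over an algebraically closed field. Its canonical reduction is a reduced affine curve, and the residue class of each smooth point of this curve is an open unit disc \cite[Sections 1 and 2]{BL}. The smooth points are dense, so every element of $B$ attains its supremum norm on such a residue class.

\subsection{Comparison}\label{app:comparison}
Let $U$ be a smooth variety over $\overline K$, and $C'$ a complete algebraically closed extension of $\overline K$. Then $U$, $U_{C'}$ and the analytification of $U_{C'}$ have the same finite \'etale covers \cite{Lu,Han}. They also have the same cohomology with coefficients in local systems, including those of $p$-power order \cite{Be2}. Hence they have the same profinite homotopy type. This is the completion of a finite complex, so $[U,V]$ is finite for every $\pi$-finite space $V$.

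\end{document}
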